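\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}
\numberwithin{equation}{section}

\title{Noetherian quasianalytic Denjoy--Carleman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I show that some non-analytic quasianalytic Denjoy--Carleman classes have Noetherian rings of germs in every dimension, while for others these rings are not Noetherian in any dimension $n\ge2$. In the plane, I determine exactly which classes are Noetherian; they include the classes of Denjoy. The main tool is a Phragm\'en--Lindel\"of argument on complex zero sets.
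\end{abstract}

\maketitle

\section{Introduction}

Childress \cite{Ch} proved in 1976 that Weierstrass division fails in every quasianalytic Denjoy--Carleman class other than the analytic one. This closes the usual route to the Noetherianity of the corresponding rings of germs, and whether these rings are Noetherian has been a long-standing open problem; see Thilliez \cite{Th08}, Bierstone and Milman \cite{BM} and Acquistapace et al.\ \cite{ABBNZ}.

To state the problem, call a sequence $M=(M_p)_{p\in\NN}$ of positive numbers a \textbf{weight} if $M_0=1$ and the quotients $m_p:=M_{p+1}/M_p$ satisfy
\begin{enumerate}
\item[(i)] $1\le m_0\le m_1\le\cdots$ and $m_p\to\infty$;
\item[(ii)] $m_p\le C^{p+1}$ for some $C$;
\item[(iii)] $\sum_p 1/((p+1)m_p)=\infty$.
\end{enumerate}
The \textbf{Denjoy--Carleman ring} $\E_n=\E_n(M)$ consists of the germs at $0\in\RR^n$ of smooth real functions $f$ such that, for some $C,B>0$ and all $\alpha\in\NN^n$,
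$$|\partial^\alpha f|\le CB^{|\alpha|}\alpha!\,M_{|\alpha|}$$
on a fixed neighbourhood of $0$. By (i), it is a local ring that properly contains the analytic germs, and these rings are closed under composition and implicit functions. By (ii), it is closed under differentiation, and its maximal ideal $\mm$ is generated by the coordinates. Condition (iii) is \textbf{quasianalyticity}: the Taylor map $f\mapsto\hat f\in\RR[\![x]\!]$ is injective. See \cite{BM,Th08} for these facts.

The ring $\E_1$ is a discrete valuation ring. For $n\ge2$, resolution of singularities yields Noetherianity in a topological sense \cite{BM}, and a germ that is formally divisible by another one is divisible by it in a larger class \cite{BBB}. On the other hand, Weierstrass preparation fails as well \cite{ABBNZ,PR}. To my knowledge, there was no weight $M$ and no $n\ge2$ for which it was known whether $\E_n(M)$ is Noetherian.

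The approach taken here shares a principle with the quasianalytic algebras of Ilyashenko \cite{Il} and Speissegger \cite{Sp}. There, a germ is determined by its asymptotic expansion because it extends to a complex domain that is large enough for a Phragm\'en--Lindel\"of principle. Noetherianity is also a matter of quasianalyticity: by Krull's theorem, it requires the Taylor map to remain injective on every quotient $\E_n/I$. I apply a principle of this kind to these quotients. The standard quadratic domains of \cite{Il,Sp} are replaced by the part of the complex zero set of $I$ that lies within distance $t$ of $\RR^n$. A germ that belongs to $I$ formally is very small on this set near the origin, and a Phragm\'en--Lindel\"of argument spreads the smallness over the rest of it. Whether enough smallness survives depends on the weight:

\begin{df}
For $t>0$, set $h(t):=\min_p M_pt^p$ and $w(t):=-\log h(t)$. For $\gamma>0$, the weight $M$ satisfies \textbf{condition} $(G_\gamma)$ if there is $A>1$ such that
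$$w(t/A)\ge e^{t^{-\gamma}}w(t)\qquad\text{for all sufficiently small }t>0.$$
\end{df}

Here is the main result.

\begin{thm}\label{main}
Let $M$ be a weight.
\begin{enumerate}
\item If $M$ satisfies $(G_2)$, then $\E_n(M)$ is Noetherian for every $n$.
\item If $M$ satisfies $(G_\gamma)$ for every $\gamma\in(0,1)$, then $\E_2(M)$ is Noetherian.
\item Conversely, if $\E_n(M)$ is Noetherian for some $n\ge2$, then $M$ satisfies $(G_\gamma)$ for every $\gamma\in(0,1)$.
\end{enumerate}
\end{thm}

Both answers to the problem therefore occur. Below, $\log_j$ is the $j$th iterate of $\log$.

\begin{cor}\label{examples}
\begin{enumerate}
\item If $m_p=(\log(p+e))^\alpha$ with $0<\alpha\le\frac12$, then $\E_n(M)$ is Noetherian for every $n$.
\item For Denjoy's weights, those with $m_p\sim\log p\cdot\log_2p\cdots\log_jp$, the ring $\E_2(M)$ is Noetherian.
\item If $\sup_p m_{p+1}/m_p=\infty$, then $\E_n(M)$ is not Noetherian for any $n\ge2$.
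\item For every weight $M$ there are weights $M',M''\le M$ such that, for all $n\ge2$, the ring $\E_n(M')$ is Noetherian and $\E_n(M'')$ is not.
\end{enumerate}
\end{cor}

Section \ref{weights} collects properties of weights and derives the corollary, and Section \ref{approx} introduces holomorphic approximations. The Phragm\'en--Lindel\"of argument is in Section \ref{PL}, and Section \ref{division} turns it into a division theorem. Parts (1) and (2) of the theorem are proved in Section \ref{noether} and part (3) in Section \ref{obstruction}. Section \ref{remarks} lists some consequences and the cases left open.

Besides standard complex analysis and commutative algebra, I use three published results.

\begin{fact}[Chaumat and Chollet \cite{CC}]\label{CC}
The local ring of all $\sum a_\alpha x^\alpha\in\RR[\![x]\!]$ such that $|a_\alpha|\le CB^{|\alpha|}M_{|\alpha|}$, for some $C$ and $B$, is Noetherian. Hence $\RR[\![x]\!]$, its completion, is faithfully flat over it.
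\end{fact}

\begin{fact}[Rolin, Speissegger and Wilkie \cite{RSW}]\label{RSW}
The expansion of the real field by the restrictions to compact boxes of all functions of the class defined by $M$ is o-minimal and polynomially bounded.
\end{fact}

\begin{fact}[Skoda \cite{Sk}]\label{skoda}
Let $g_0,\dots,g_i$ and $u$ be holomorphic on a pseudoconvex domain in $\CC^n$, where $1\le i\le n$. Set $\phi:=\sum|g_l|^2$, and let $\theta>0$. If $I:=\int|u|^2\phi^{-i-1-\theta}$ is finite, then $u=\sum b_lg_l$ with holomorphic $b_l$ such that $\int\sum|b_l|^2\phi^{-i-\theta}\le(1+i/\theta)I$.
\end{fact}

\section{Weights}\label{weights}

Set $p(t):=\#\{q:\ tm_q<1\}$. The sequence $M_qt^q$ decreases for $q\le p(t)$, and its minimum $h(t)$ is attained at $q=p(t)$. Thus
$$w(t)=\sum_q\log^+\frac1{tm_q}.$$
In particular, $w$ is continuous and strictly decreasing on $(0,1/m_0]$, and $\log(1/t)=o(w(t))$ as $t\to0$. For $t<1<\theta$, we have
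\begin{equation}\label{pw}
p(\theta t)\log\theta\le w(t)\le p(t)\log(1/t).
\end{equation}

\begin{proof}[Proof of Corollary \ref{examples} from Theorem \ref{main}]
By \eqref{pw},
\begin{equation}\label{gain}
\log\frac{w(t/8)}{w(t)}\ge\log\frac{p(t/4)}{p(t)}-O\big(\log_2(1/t)\big).
\end{equation}
In (1) we have $\log p(t)\sim t^{-1/\alpha}$, so $(G_2)$ holds. In (2), $\log p(t)$ is regularly varying of index $1$ in $1/t$, so $(G_\gamma)$ holds for all $\gamma<1$.

For (3), let $A>1$. There are arbitrarily large $p$ with $m_p\ge eAm_{p-1}$. For $t:=1/(em_{p-1})$ we get $p(t)=p(t/A)=p\le w(t)$, hence $w(t/A)\le(1+\log A)w(t)$. So $(G_\gamma)$ fails for every $\gamma$.

For (4), set $m'_p:=2^j$ and $m''_p:=j!$ for $p_j\le p<p_{j+1}$, where $0=p_0<p_1<\cdots$ grows so fast that $m'_p,m''_p\le m_p$ and $p_{j+1}\ge e^{5^j}p_j$. Then (3) applies to $M''$. For $M'$ and $2^{-j-1}\le t<2^{-j}$, we have $p(t)=p_{j+1}$ and $p(t/4)=p_{j+3}$, so \eqref{gain} gives $(G_2)$.
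\end{proof}

\subsection*{Convention} In Sections \ref{approx}--\ref{noether}, the weight satisfies $(G_\gamma)$ for some $\gamma>0$, with constant $A$. Then $w(At)=o(w(t))$, so for any constants $B$ and $C$,
\begin{equation}\label{absorb}
Ct^{-C}h(Bt)^{1/C}\le h(ABt)\qquad\text{for small }t.
\end{equation}
The letter $C$ denotes constants that do not depend on $t$.

\section{Holomorphic approximations}\label{approx}

Write $z=x+iy\in\CC^n$, and set $T(r,t):=\{z:\ |x|<r,\ |y|<t\}$. For a smooth function $g$ of $x$ and $N\in\NN$, set
$$g^{[N]}(z):=\sum_{|\beta|\le N}\partial^\beta g(x)\frac{(iy)^\beta}{\beta!}.$$

\begin{lemma}\label{two}
Let $u$ be holomorphic on the ball of radius $4\rho$ around $x\in\RR^n$. Assume that $|u|\le\Lambda$ on this ball and $|u|\le\epsilon\le\Lambda$ at its real points. Then $|u(x+iy)|\le\sqrt{\Lambda\epsilon}$ for $|y|\le\rho$.
\end{lemma}

\begin{proof}
Apply the two-constants theorem to $\tau\mapsto u(x+\tau y/|y|)$ on the upper half of the disc $|\tau|<4\rho$. The harmonic measure of the diameter at $i|y|$ exceeds $\frac12$.
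\end{proof}

The next lemma is a variant of Dyn'kin's almost holomorphic extension \cite{Dy}.

\begin{lemma}\label{approximants}
Let $f\in\E_n$. There are $r_0,B>0$ and, for all small $t$, holomorphic functions $f_t$ on $T(r_0,10t)$ such that
\begin{enumerate}
\item $|f_t-f|\le h(Bt)$ at the real points;
\item $\partial^\alpha f_t=(\partial^\alpha f)^{[N]}+O(t^{N+1})$ on $T(r_0,10t)$, for all $\alpha$ and $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say $|\partial^\beta f|\le CB_0^{|\beta|}\beta!\,M_{|\beta|}$ for $|x|\le3r_0$. Set $s:=24nB_0t$, $p:=p(s)$ and $g:=f^{[p-1]}$. On $T(3r_0,12t)$, the terms of degree $q$ in $g$ add up to at most $C2^{-q}M_qs^q$, so $g=f^{[N]}+O(t^{N+1})$. Moreover,
$$\frac{\partial g}{\partial\bar z_l}=\frac12\sum_{|\beta|=p-1}\partial^{\beta}\partial_lf(x)\frac{(iy)^\beta}{\beta!}=O\big(h(s)/t\big).$$
By H\"ormander's $L^2$ estimate \cite[Chapter 4]{Ho} on this convex domain, there is $v$ with $\bar\partial v=\bar\partial g$ and $\|v\|_2\le Ch(s)/t$. The interior estimate for $\bar\partial$ gives $|v|\le Ct^{-n-1}h(s)$ on $T(2r_0,11t)$. Set $f_t:=g-v$. Then (1) follows from \eqref{absorb}, and (2) holds for $\alpha=0$.

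For general $\alpha$, fix $z=x+iy$. On the ball of radius $t/2$ around $z$, the function $f_t$ differs by $O(t^{N+|\alpha|+1})$ from the Taylor polynomial of $f$ at $x$ of degree $N+|\alpha|$. Now apply Cauchy's estimates.
\end{proof}

I call the $f_t$ \textbf{approximants} of $f$; a polynomial is taken as its own approximant. Property (2) passes to sums, products and derivatives. It implies that each derivative of $f_t$ is bounded uniformly in $t$.

\begin{df}
Define $t_j$ by $w(t_j)=2^j$, and set $\epsilon_j:=h(t_j)=e^{-2^j}$. A sequence of numbers $\Lambda_j\ge0$ is \textbf{moderate} if $\log^+\Lambda_j=o(2^j)$. It is \textbf{negligible} if there is $\eta>0$ such that $\Lambda_j\le\epsilon_j^\eta$ for large $j$.

A \textbf{family} is a sequence $u=(u_j)$ of holomorphic functions on $T(r,ct_j)$, for some $r,c>0$ and all large $j$. Two families are identified if they agree for large $j$ after decreasing $r$ and $c$. A family is moderate or negligible if $\sup|u_j|$ is so for some $r$ and $c$. Let $\R$ be the ring of moderate families modulo the ideal of negligible ones.
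\end{df}

The sequence $1/t_j$ is moderate, so partial derivatives act on $\R$. Since $t_j/A\le t_{j+1}<t_j$ for large $j$, the \textbf{shift} $(\sigma u)_j:=u_{j+1}$ is a ring endomorphism of $\R$.

\begin{prop}\label{shift}
\begin{enumerate}
\item The map $\sigma-1:\R\to\R$ is surjective.
\item If $\sigma u=u$ in $\R$, then the $u_j$ converge near $0\in\RR^n$, with all derivatives. Taking this limit is an isomorphism from $\ker(\sigma-1)$ onto $\E_n\otimes\CC$. Its inverse maps $f\in\E_n$ to $(f_{ct_j})_j$, for any sufficiently small $c>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $u$ is moderate, then so is $v_j:=\sum_{j_0\le i<j}u_i$, and $\sigma v-v=u$.

(2) Suppose that $|u_{j+1}-u_j|\le\epsilon_j^{\eta}$ on $T(r,ct_j)$. For large $j$ and all $q$, we have $\epsilon_j^{\eta/2}\le h(At_j)\le M_q(At_j)^q$. Cauchy's estimates give
$$|\partial^\alpha(u_{j+1}-u_j)(x)|\le\epsilon_j^{\eta/2}(nA/c)^{|\alpha|}\alpha!\,M_{|\alpha|}\qquad\text{for real }|x|<r/2.$$
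So the limit exists and belongs to $\E_n\otimes\CC$. If it is $0$, then $u_j$ is negligible at the real points, so $u=0$ in $\R$ by Lemma \ref{two}. Finally, let $f\in\E_n$ and $c\le1/B$. Then $f_{ct_{j+1}}-f_{ct_j}$ is bounded, and it is at most $2\epsilon_j$ at the real points. By Lemma \ref{two}, the family $(f_{ct_j})$ is fixed by $\sigma$, and its limit is $f$.
\end{proof}

From now on, $\E_n\otimes\CC$ is identified with $\ker(\sigma-1)$.

\section{The Phragm\'en--Lindel\"of argument}\label{PL}

\begin{df}
Let $1\le k<n$ and $F=(F_1,\dots,F_k)\in\mm^{\oplus k}$, and set
$$\Delta:=x_n\det\big(\partial_lF_i\big)_{1\le i,l\le k}.$$
The tuple $F$ is \textbf{admissible} if the ideal $(\hat F,\hat\Delta)$ of $\RR[\![x]\!]$ has height $k+1$.
\end{df}

Fix an admissible $F$ with approximants $F_t$, and set
$$\Delta_t:=z_n\det\big(\partial_lF_{i,t}\big)_{1\le i,l\le k},\qquad Y_t:=\{z\in T(r_0,10t):\ F_t(z)=0\}.$$
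Then $\Delta_t$ satisfies Lemma \ref{approximants}(2) with respect to $\Delta$. Where $\Delta_t\ne0$, the differential $dF_t$ has a right inverse of norm at most $C/|\Delta_t|$, and $Y_t$ is a complex manifold.

\begin{prop}\label{pl}
Assume one of the following:
\begin{enumerate}
\item[(a)] $M$ satisfies $(G_2)$;
\item[(b)] $n=2$, $M$ satisfies $(G_\gamma)$ for all $\gamma<1$, and $F$ is a polynomial whose homogeneous part of lowest degree does not vanish at $(1,0)$.
\end{enumerate}
Let $f\in\E_n$ be such that $\hat f\in(\hat F)$. Then there are $r,c,B>0$ such that, for all small $t$,
$$|f_t|\le h(Bt)\qquad\text{on }Y_t\cap T(r,ct).$$
\end{prop}

The proof needs three lemmas. The first one extracts the information contained in the Taylor series.

\begin{lemma}\label{core}
If $\hat f\in(\hat F)$, there is $B_0$ such that $|f_t|\le h(B_0t)$ on $Y_t\cap\{|z|\le t\}$, for all small $t$.
\end{lemma}

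\begin{proof}
By Fact \ref{CC}, $\hat f=\sum\hat a_i\hat F_i$, where the coefficients of the $\hat a_i$ satisfy $|a_{i,\alpha}|\le CB_1^{|\alpha|}M_{|\alpha|}$. Let $s:=B_2t$ with a large constant $B_2$, let $p:=p(s)$, and let $a_i$ be the sum of the terms of $\hat a_i$ of degree less than $p$. Then $a_i$ is bounded on $\{|z|\le5t\}$, uniformly in $t$.

For real $|x|\le5t$, expand $f$ by Taylor's formula with remainder of order $p$. In each product $a_{i,\alpha}x^\alpha F_i$, expand $F_i$ with remainder of order $p-|\alpha|$. The polynomial parts cancel in $f-\sum a_iF_i$. Since $M_qM_{p-q}\le M_p$, we obtain
$$\Big|f-\sum a_iF_i\Big|\le C(p+1)2^{-p}M_ps^p\le Ch(s).$$
Thus $f_t-\sum a_iF_{i,t}$ is bounded on $\{|z|\le5t\}$, and it is $O(h(B_3t))$ at the real points, for some $B_3$. Now use Lemma \ref{two} and \eqref{absorb}.
\end{proof}

The second lemma allows us to step away from the singular points of $Y_t$.

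\begin{lemma}\label{move}
There are $a\in\NN$ and $r_1>0$ with the following property. Let $t$ be small, let $u$ be holomorphic on $T(r_0,10t)$, and let $z\in Y_t$ with $|z|\le r_1$ and $|y|\le2t$. Then there is $z'\in Y_t$ such that
$$|z'-z|\le t^4,\qquad|u(z')|\ge|u(z)|,\qquad|\Delta_t(z')|\ge t^a.$$
\end{lemma}

\begin{proof}
Choose real linear forms $\ell=(\ell_1,\dots,\ell_{n-k-1})$ such that $G:=(F,\Delta,\ell)$ generates an ideal of finite codimension $d$ in $\RR[\![x]\!]$. Set $G_t:=(F_t,\Delta_t,\ell)$. Let $\Pi_\tau:\CC^n\to\CC^n$ be the general polynomial map of degree at most $d$ without constant term, where $\tau$ is its vector of coefficients. Let $\tau_0$ correspond to the Taylor polynomial of $G$ at $0$. By Nakayama's lemma, $\Pi_{\tau_0}$ generates the same ideal as $\hat G$.

By the analytic preparation theorem, $\CC\{\tau-\tau_0,v\}/(\Pi_\tau(v))$ is generated by $d$ elements as a module over $\CC\{\tau-\tau_0\}$. So for $l=1,\dots,n$, there is a polynomial $P_l(\tau,v_l)$, monic of degree $d$ in $v_l$, such that $|P_l(\tau,v_l)|\le C|\Pi_\tau(v)|$ near $(\tau_0,0)$.

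If $r_1$ and $t$ are small, then $G_t(z+v)-G_t(z)=\Pi_\tau(v)+O(|v|^{d+1})$ for some $\tau$ close to $\tau_0$. Set $\rho:=t^4/n$. Choose $\rho_l\in[\rho/2,\rho]$ at distance at least $\rho/(4d+4)$ from the moduli of the roots of $P_l(\tau,\cdot)$. Then there is a constant $c>0$ such that $|G_t-G_t(z)|\ge c\rho^d$ on the boundary of the polydisc with centre $z$ and radii $\rho_l$.

The analytic set $\{F_t=0,\ \ell=\ell(z)\}$ has positive dimension at each of its points. By the maximum principle, it contains a point $z''$ on the boundary of the polydisc with $|u(z'')|\ge|u(z)|$. There we have $|\Delta_t(z'')-\Delta_t(z)|\ge c\rho^d$. So one of $z$ and $z''$ can serve as $z'$, with $a:=4d+1$.
\end{proof}

The third lemma replaces any study of the topology of $Y_t$. It is a quantitative form of Milnor's observation \cite[Section 3]{Mi} that the gradients of two nonnegative functions cannot point in opposite directions near a common zero.

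\begin{lemma}\label{gradient}
For every $a\ge1$, there is $r_2>0$ with the following property. Let $z\in Y_t$ be such that $t\le|z|\le r_2$, $|y|\le2t$ and $|\Delta_t(z)|\ge t^a/2$, and let $0\le\mu\le t^{-2}$. Then the differential at $z$ of
$$|z|+\mu|y|^2-t^2\log|\Delta_t|$$
has norm greater than $\frac14$ on $\ker dF_t(z)$.
\end{lemma}

\begin{proof}
Fix an integer $N\ge2a+2$, and set $P:=F^{[N]}$ and $Q:=\Delta^{[N]}$. Near $0$, these maps are definable in the structure of Fact \ref{RSW}. Let $S$ be the definable set of all small $z\ne0$ with $Q(z)\ne0$ for which there exist $\mu\ge0$, $\nu\in[0,|z|^2]$ and $\xi\in\CC^k$ such that $|\xi||P(z)|\le|z|^2$ and
\begin{equation}\label{crit}
\big|\,d|z|+\mu\,d|y|^2-\nu\,d\log|Q|-\re(\xi\cdot dP)\,\big|\le\tfrac12\quad\text{at }z.
\end{equation}

I claim that $0$ is not in the closure of $S$. Otherwise, there is a definable $C^1$ curve $s\mapsto(z,\mu,\nu,\xi)$ satisfying these conditions, with $|z(s)|=s$ for small $s>0$. Every definable function $g$ of $s$ is monotone near $0$ and, by polynomial boundedness, satisfies $|\dot g|\le C|g|/s$. It follows that $|\dot z|\to1$ as $s\to0$, and that
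$$\frac d{ds}|y|^2\ge0,\qquad\nu\Big|\frac d{ds}\log|Q|\Big|\le Cs,\qquad|\xi|\Big|\frac d{ds}P\Big|\le Cs.$$
So the value of the covector in \eqref{crit} on $\dot z$ is at least $1-O(s)$. This contradicts \eqref{crit} and proves the claim.

Now suppose the conclusion of the lemma fails at $z$. The differential in question has norm $O(t^{-a})$, and $dF_t$ has a right inverse of norm $O(t^{-a})$. So this differential lies within $\frac14$ of $\re(\xi\cdot dF_t)$, for some $\xi=O(t^{-2a})$. By Lemma \ref{approximants}(2), the differences $P-F_t$ and $Q-\Delta_t$ are $O(t^{N+1})$, and their differentials are $O(t^N)$. Replacing $F_t$ and $\Delta_t$ by $P$ and $Q$ therefore causes an error $O(t^{N-2a})$, and $|\xi||P(z)|=O(t^3)$. If $r_2$ is small, it follows that $z\in S$, with $\nu=t^2$. For small $r_2$, this contradicts the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pl} under (a)]
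Take $B_0$ from Lemma \ref{core}, $a$ and $r_1$ from Lemma \ref{move}, and $r_2$ from Lemma \ref{gradient}. Choose $r\in(0,1)$ so small that $4r\le\min\{r_1,r_2\}$, that $300r^2\le(AB_0)^{-2}$, and that $|f_t|\le1/e$ and $|\Delta_t|\le1$ on the compact set
$$X:=Y_t\cap\{|z|\le4r,\ |y|\le2t\}$$
for all small $t$. Set $W:=w(B_0t)$, $K:=100r/t$ and
\begin{align*}
\Phi&:=\frac{|z|}t+\frac{r|y|^2}{t^3},&\Psi&:=\Phi-t\log|\Delta_t|,\\
\psi&:=e^{-K\Psi}-e^{-3Kr/t},&H&:=-\log|f_t|.
\end{align*}
On $X$ we have $\Psi\ge\Phi\ge0$ and $H\ge1$. For small $t$, a step of length $t^4$ changes $\Phi$ by at most $t^2$. I claim that
\begin{equation}\label{barrier}
\psi\le H/W\quad\text{on }X.
\end{equation}

The function $\psi/H$ is continuous on $X$, with value $0$ at the zeros of $f_t$. Suppose its maximum $\lambda$ is positive and attained at $z_*$. Then $\Psi(z_*)<3r/t$, so $|z_*|<3r$ and $|y_*|<\sqrt3\,t$. Lemma \ref{move} with $u=f_t$ gives $z'\in X$ such that $H(z')\le H(z_*)$ and $|\Delta_t(z')|\ge t^a$. By maximality, $\Psi(z')\ge\Psi(z_*)$. Since $|\Phi(z')-\Phi(z_*)|\le t^2$, we get $|\Delta_t(z_*)|\ge e^{-t}t^a\ge t^a/2$.

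Assume that $|z_*|>t$. By Lemma \ref{gradient} with $\mu=r/t^2$, there is a holomorphic disc in $Y_t$ through $z_*$, with unit tangent vector there, along which $|\nabla\Psi|>1/(4t)$ at $z_*$. Along this disc, $H$ and $\log|\Delta_t|$ are harmonic, and the Laplacian of $\Psi$ at $z_*$ satisfies
$$\nabla^2\Psi\le\frac2{t|z_*|}+\frac{2r}{t^3}\le\frac{4r}{t^3}.$$
Therefore, at $z_*$,
$$\nabla^2(\psi-\lambda H)=Ke^{-K\Psi}\big(K|\nabla\Psi|^2-\nabla^2\Psi\big)>0.$$
This is impossible, because $\psi-\lambda H$ has a local maximum there. Hence $|z_*|\le t$, and Lemma \ref{core} gives $\lambda\le1/W$. This proves \eqref{barrier}.

Now let $z\in Y_t$ with $|z|\le r$ and $|y|\le t$, and take $z'$ from Lemma \ref{move}. Then $\Psi(z')\le2r/t+1$, so $\psi(z')\ge e^{-3Kr/t}$ for small $t$. By \eqref{barrier} and $(G_2)$,
$$H(z)\ge H(z')\ge w(B_0t)\,e^{-300r^2/t^2}\ge w(AB_0t).\qedhere$$
\end{proof}

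\begin{proof}[Proof of Proposition \ref{pl} under (b)]
Near $0$, the curve $F=0$ consists of finitely many Puiseux branches $z_1=\zeta(u)$, where $u:=z_2$, with $|\zeta(u)|\le C|u|$ and $|\zeta'(u)|\le C$. Let $r$ and $c$ be small, and let $(\zeta(u_0),u_0)\in T(r,ct)$. By symmetry, assume that $s:=\re u_0\ge0$. If $s\le4ct$, then Lemma \ref{core} applies. So let $s>4ct$, and regard $\zeta$ as a holomorphic function on a small right half-disc.

We have $|\im\zeta(s)|\le Cct$. On the positive axis near $0$, either $\im\zeta=0$, or $|\im\zeta(u)|$ is increasing and comparable to $u^b$ for some $b\ge1$. So for small $c$, the branch maps the rectangle
$$R:=\{ct\le\re u\le s+2ct,\ |\im u|\le2ct\}$$
into $T(r_0,t)$, and it maps the left side of $R$ into $\{|z|\le t\}$. The function $v(u):=f_t(\zeta(u),u)$ is holomorphic on $R$, and $|v|\le1$ there.

Suppose that $\im\zeta\ne0$. Then $s\le Ct^{1/b}$. The harmonic measure at $u_0$ of the left side of $R$ is at least $e^{-Cs/t}$. By Lemma \ref{core} and the two-constants theorem,
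$$-\log|v(u_0)|\ge w(B_0t)\exp\big(-Ct^{1/b-1}\big).$$
Condition $(G_\gamma)$ with $1-1/b<\gamma<1$ now gives the required bound.

Suppose that $\im\zeta=0$. For a suitable $q\in\NN$, the germ $\tau\mapsto f(\zeta(\tau^q),\tau^q)$ belongs to $\E_1$ and has Taylor series $0$, so it vanishes. Hence $|v|\le h(Bt)$ on $R\cap\RR$. The two-constants theorem on a half-disc with centre $s$ and radius $2ct$ gives $|v(u_0)|\le h(Bt)^{1/4}$, and \eqref{absorb} finishes the proof.
\end{proof}

\section{Division}\label{division}

The goal of this section is the following statement.

\begin{prop}\label{divide}
Let $F$ be admissible, and assume (a) or (b) of Proposition \ref{pl}. If $f\in\E_n$ and $\hat f\in(\hat F)$, then $\Delta^{4k+3}f\in(F)\E_n$.
\end{prop}

Fix a small $c>0$. By Proposition \ref{shift}, the elements $F$ and $\Delta$ of $\R$ are represented by the families $(F_{ct_j})$ and $(\Delta_{ct_j})$; I omit the index $j$ from the notation. By Cramer's rule, there are holomorphic vector fields $D_1,\dots,D_k$, bounded uniformly in $j$, such that
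\begin{equation}\label{cramer}
D_iF_l=\delta_{il}\Delta.
\end{equation}
For $0\le i\le k$, a moderate family $u$ is \textbf{negligible on $Y^i$} if the supremum of $|u_j|$ over $\{F_1=\dots=F_i=0\}\cap T(r,c't_j)$ is negligible, for some $r,c'>0$.

\begin{lemma}\label{skodalemma}
If $u$ is moderate and negligible on $Y^i$, then $\Delta^3u$ belongs to $(F_1,\dots,F_i)\R$.
\end{lemma}

\begin{proof}
For $i=0$, we have $u=0$ in $\R$. So let $i\ge1$ and $E:=(F_1,\dots,F_i)$, and say $|u|\le\varepsilon:=\epsilon_j^\eta$ where $E=0$. Set $\phi:=|E|^2+\varepsilon^2$. Below, $\Lambda$ denotes moderate quantities, and I decrease $r$ and $c'$ finitely many times.

By \eqref{cramer}, $dE$ has a right inverse of norm at most $C/|\Delta|$. Suppose that $|E(z)|<c_1t_j|\Delta(z)|^2$, where $c_1$ is a small constant. Since the second derivatives of $E$ are bounded, the inverse function theorem gives a zero of $E$ within distance $C|E(z)|/|\Delta(z)|$ of $z$. Hence $|u(z)|\le\varepsilon+\Lambda|E(z)|/|\Delta(z)|$. At all other points, $|\Delta|^2\le\Lambda|E|$. In both cases,
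\begin{equation}\label{pointwise}
|\Delta^2u|^2\le\Lambda\phi.
\end{equation}

Set $\theta:=2^{-j}$. The function $\phi^\theta$ is bounded uniformly in $j$, and the Cauchy--Schwarz inequality gives $dd^c\phi^\theta\ge\theta^2\phi^{\theta-1}dd^c|E|^2$. Also, $|\Delta|^2$ is at most a constant times the sum of the squared moduli of the $i\times i$ minors of $dE$. The Chern--Levine--Nirenberg inequality \cite{CLN}, applied on balls of radius comparable to $t_j$, yields
$$\int|\Delta|^2\phi^{i\theta-i}\le C\theta^{-2i}\int(dd^c\phi^\theta)^i\wedge(dd^c|z|^2)^{n-i}\le\Lambda.$$
Since $\phi^{-\theta}\le\varepsilon^{-2\theta}=e^{2\eta}$, it follows from \eqref{pointwise} that $\int|\Delta^3u|^2\phi^{-i-1-\theta}\le\Lambda$.

By Fact \ref{skoda}, $\Delta^3u=\varepsilon b_0+\sum_{l\le i}b_lF_l$, where the $b_l$ have moderate $L^2$ norms. So they are moderate on a smaller tube, and $\varepsilon b_0$ is negligible.
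\end{proof}

Let $e_1,\dots,e_k$ be the standard basis of $\R^k$, and call the vectors $F_le_m-F_me_l$ the \textbf{trivial relations}.

\begin{lemma}\label{syzygy}
Let $a=(a_1,\dots,a_i,0,\dots,0)\in\R^k$ be such that $a\cdot F=0$. Then $\Delta^{4i}a$ is an $\R$-linear combination of trivial relations.
\end{lemma}

\begin{proof}
By induction on $i$; the case $i=0$ is clear. Let $i\ge1$. Both $a\cdot F$ and $D_i(a\cdot F)$ are negligible. By \eqref{cramer}, the families $a_iF_i$ and $\Delta a_i+F_iD_ia_i$ are therefore negligible on $Y^{i-1}$. Hence so is
$$\Delta a_i^2=a_i(\Delta a_i+F_iD_ia_i)-(a_iF_i)D_ia_i,$$
and so is $\Delta a_i$. By Lemma \ref{skodalemma}, $\Delta^4a_i=\sum_{l<i}b_lF_l$ with $b_l\in\R$. Now apply the inductive hypothesis to $\Delta^4a-\sum_{l<i}b_l(F_le_i-F_ie_l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{divide}]
If $c$ is small enough, then $(f_{ct_j})$ is negligible on $Y^k$ by Proposition \ref{pl}. By Lemma \ref{skodalemma}, $\Delta^3f=a\cdot F$ for some $a\in\R^k$. Since $\sigma$ fixes $\E_n$, we have $(\sigma a-a)\cdot F=0$. By Lemma \ref{syzygy} and Proposition \ref{shift}(1), there are $b_{lm}\in\R$ such that
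$$\Delta^{4k}(\sigma a-a)=\sum(\sigma b_{lm}-b_{lm})(F_le_m-F_me_l).$$
The vector $a':=\Delta^{4k}a-\sum b_{lm}(F_le_m-F_me_l)$ is fixed by $\sigma$, so its entries belong to $\E_n\otimes\CC$. Since $a'\cdot F=\Delta^{4k+3}f$, taking real parts finishes the proof.
\end{proof}

\section{Noetherianity}\label{noether}

Write $\E:=\E_n$ and $\hat\E:=\RR[\![x]\!]$. For an ideal $I$ of $\E$, set $\hat I:=I\hat\E$. The ring $\hat\E$ is the $\mm$-adic completion of $\E$. So if $\E/I$ is Noetherian, then $\hat\E/\hat I$ is its completion and is faithfully flat over it. In that case, for every ideal $J$,
\begin{equation}\label{flat}
(\hat I+\hat J)\cap\E=I+J\qquad\text{and}\qquad(I:J)\hat\E=\hat I:\hat J.
\end{equation}

Assume the hypothesis of Theorem \ref{main}(1), or let $n=2$ and assume that of Theorem \ref{main}(2). Suppose, for a contradiction, that $\E$ is not Noetherian. Let $k$ be the largest height of $\hat I$, as $I$ ranges over the ideals that are not finitely generated. Enlarge an ideal $I$ that attains this height to an ideal $\pp$ that is maximal among those not finitely generated. By Cohen's argument \cite[Theorem 3.4]{Ma}, $\pp$ is prime. Moreover:
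\begin{enumerate}
\item[(N1)] $\hat\pp$ has height $k$, and $\E/\pp$ is Noetherian;
\item[(N2)] $\E/J$ is Noetherian whenever $\hat J$ has height greater than $k$.
\end{enumerate}
By quasianalyticity, $k\ge1$. If $k=n$, then \eqref{flat} shows that $\pp$ contains a power of $\mm$, so that $\pp=\mm$ is finitely generated. Hence $1\le k<n$.

\begin{lemma}\label{radical}
The ideal $\hat\pp$ is radical, and all its minimal primes have height $k$.
\end{lemma}

\begin{proof}
Let $s$ be the rank, over the fraction field of $\E/\pp$, of the matrix formed by the gradients of all elements of $\pp$. Choose $g_1,\dots,g_s\in\pp$ whose gradients are independent modulo $\pp$. The kernel of this matrix provides $n-s$ derivations $\sum b_l\partial_l$, with $b_l\in\E$, that are independent modulo $\pp$ and map $\pp$ into $\pp$. They map $\hat\pp$ into $\hat\pp$.

Let $\qq$ be an associated prime of $\hat\pp$. By flatness, $\qq\cap\E=\pp$, so both independence statements hold modulo $\qq$. By Seidenberg's theorem \cite{Se}, a derivation of a Noetherian $\mathbb Q$-algebra that preserves an ideal preserves its associated primes. So the gradients of the elements of $\qq$ have rank at most $s$ modulo $\qq$. By the Jacobian criterion for formal power series \cite[Section 30]{Ma}, this rank equals the height of $\qq$. It follows that $\qq$ has height $s$ and that $g_1,\dots,g_s$ generate $\qq\hat\E_\qq$. As this holds for every associated prime, $\hat\pp$ is radical and $s=k$.
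\end{proof}

\begin{lemma}\label{choose}
After a change of coordinates, $\pp$ contains an admissible tuple $F=(F_1,\dots,F_k)$. If $n=2$, then $F$ can be taken to be a polynomial as in Proposition \ref{pl}(b).
\end{lemma}

\begin{proof}
After a linear change of coordinates, $\hat\E/\hat\pp$ is finite over $S:=\RR[\![x_{k+1},\dots,x_n]\!]$. So $\hat\pp$ contains a monic polynomial $P_i\in S[x_i]$ for each $i\le k$. By Lemma \ref{radical}, we may take $P_i$ square-free, hence with nonzero discriminant. The ideal generated by $P_1,\dots,P_k$ and $x_n\prod_i\partial_iP_i$ then contains a nonzero element of $S$, so it has height $k+1$. This height does not change if the $P_i$ are perturbed by terms of sufficiently high order, because a system of parameters remains one under such perturbations. Since $\pp$ is dense in $\hat\pp$, the first assertion follows.

If $n=2$, then $k=1$ and $\hat F$ is reduced. So $F$ is either a coordinate, or it has an algebraically isolated critical point. By Tougeron's finite determinacy theorem \cite{To}, whose proof uses only Taylor's formula and the implicit function theorem, a change of coordinates with components in $\E$ turns $F$ into a polynomial. After a generic linear change, its part of lowest degree does not vanish at $(1,0)$. Then $F$ has no factor in common with $x_2\partial_1F$, so it is admissible.
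\end{proof}

Fix such an $F$, and set $\cc:=(F)\E$. Then $\Delta\notin\pp$, by comparison of heights. The ideal $\hat\cc$ is a complete intersection of height $k$, the element $\Delta$ is not a zero divisor modulo $\hat\cc$, and the ring $(\hat\E/\hat\cc)[1/\Delta]$ is regular. So $\hat\cc$ is radical. By Lemma \ref{radical}, $\hat\cc=\hat\pp\cap\bb$, where $\bb$ is the intersection of the minimal primes of $\hat\cc$ that do not contain $\hat\pp$. Distinct minimal primes of a regular ring are comaximal, so
\begin{equation}\label{comax}
\Delta^N\in\hat\pp+\bb\qquad\text{for some }N\ge1.
\end{equation}
The ideal $\bb$ is only formal. The next lemma produces an element of it in $\E$, by the usual lifting of idempotents.

\begin{lemma}\label{idempotent}
There is $g\in\E\setminus\pp$ such that $\hat g\in\bb$.
\end{lemma}

\begin{proof}
Set $J:=\cc+(\Delta^{2N+1})$. By (N2), the ring $\E/J$ is Noetherian. So \eqref{flat} gives $\bb\subseteq\hat J:\hat\pp=(J:\pp)\hat\E$. By \eqref{comax} and \eqref{flat} again,
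$$\Delta^N=e+b\qquad\text{with }e\in\pp\text{ and }b\in J:\pp.$$
Since $eb\in J$, we have $eb\equiv\Delta^{2N}\rho$ modulo $\cc$, for some $\rho\in\mm$. Let $s:=\sqrt{1-4\rho}\in\E$, with $s(0)=1$, and set
$$g_\pm:=b-e\pm s\Delta^N.$$
Then $g_+g_-=(b-e)^2-(1-4\rho)\Delta^{2N}\in\cc$. Modulo $\pp$ we have $g_+\equiv(1+s)\Delta^N$, so $g_+\notin\pp$.

Let $\rr$ be a minimal prime of $\bb$, and compute in the domain $\hat\E/\rr$, where $\Delta\ne0$. By \eqref{comax}, $\Delta^N$ is congruent to an element of $\hat\pp$. Since $b\hat\pp\subseteq\hat J$, it follows that $b\Delta^N\in(\Delta^{2N+1})$, so $b=\Delta^{N+1}\beta$ for some $\beta$. Therefore
$$g_-=\Delta^N(2\Delta\beta-1-s)\ne0,$$
and hence $g_+=0$ in $\hat\E/\rr$. So $g:=g_+$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1,2)]
Let $g$ be as in Lemma \ref{idempotent}. For $f\in\pp$ we have $\hat g\hat f\in\hat\cc$. So by Proposition \ref{divide}, the germ $g_1:=\Delta^{4k+3}g$ satisfies
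$$g_1\notin\pp\qquad\text{and}\qquad g_1\pp\subseteq\cc.$$
By the maximality of $\pp$, we have $\pp+(g_1)=I+(g_1)$ for some finitely generated ideal $I\subseteq\pp$. Let $f\in\pp$, and write $f=f'+g_1u$ with $f'\in I$. Then $g_1u\in\pp$, so $u\in\pp$, so $g_1u\in\cc$. Thus $\pp=I+\cc$ is finitely generated, a contradiction.
\end{proof}

\section{The obstruction}\label{obstruction}

In this section $M$ is an arbitrary weight. When $(G_\gamma)$ fails, the complex zero set of $x_1^{2k}+x_2^2$ stays close to $\RR^2$ for too long: a function can be very small on it near the origin without being small enough further out. For non-quasianalytic classes, the loss of regularity in the division by such polynomials was found by Thilliez \cite{Th02}.

Since $\E_2$ is a quotient of $\E_n$, Theorem \ref{main}(3) follows from Krull's theorem and the next proposition.

\begin{prop}
Assume that $(G_\gamma)$ fails for some $\gamma\in(0,1)$. Choose $k\in\NN$ with $1-1/k>\gamma$, and set $\varphi:=x_1^{2k}+x_2^2$. Then there is $f\in\E_2$ such that $\hat f\in\varphi\RR[\![x]\!]$ but $f\notin\varphi\E_2$.
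\end{prop}

\begin{proof}
Suppose not. Let $X$ be the Banach space of all smooth $f$ on $[-1,1]^2$ such that $\hat f\in\varphi\RR[\![x]\!]$ and
$$\|f\|:=\sup_{\alpha,x}\frac{|\partial^\alpha f(x)|}{\alpha!\,M_{|\alpha|}}<\infty.$$
For $B\in\NN$, let $X_B$ be the set of all $f\in X$ such that $|\partial_2^q(f/\varphi)(s,0)|\le B^{q+1}q!\,M_q$ for all $q$ and all $s\in(0,1/B]$. These sets are closed, convex and symmetric, and they cover $X$ by assumption. By Baire's theorem, there are $B,C\ge1$ such that
\begin{equation}\label{baire}
|\partial_2^q(f/\varphi)(s,0)|\le C\|f\|B^qq!\,M_q\qquad(f\in X,\ q\in\NN,\ 0<s\le1/B).
\end{equation}

Set $A:=2^{k+2}eB$. There are arbitrarily small $t$ with $w(t/A)<e^{t^{-\gamma}}w(t)$. For such a $t$, set
$$t':=t/A,\quad W:=w(t),\quad W':=w(t'),\quad p:=p(t),\quad s:=(t/eB)^{1/k},$$
as well as $K:=W'/t'^2$ and
$$H(z_1):=\exp\big(-W-p\,e^{(s-z_1)/t}\big),\qquad f:=H\cdot\big(1-e^{-K\varphi}\big).$$
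The function $f$ is entire, real on $\RR^2$ and divisible by $\varphi$.

I claim that $\|f\|\le2$ for small $t$. For $|y_1|\le t$, we have
$$|H|\le\exp\big(-W-\tfrac p2e^{(s-x_1)/t}\big)\le h(t),$$
so $\|H\|\le1$ by Cauchy's estimates. Since $p\ge W/\log(1/t)$ by \eqref{pw}, and $s/t$ is a constant multiple of $t^{1/k-1}$, we also have
$$|H|\le e^{-3W'}\qquad\text{for }x_1\le s/2\text{ and }|y_1|\le t.$$
Now let $|y_1|,|y_2|\le t'$. Then $\re\varphi\ge\frac12x_1^{2k}-2t'^2$. Hence $|e^{-K\varphi}|\le e^{2W'}$. For $x_1\ge s/2$, the choice of $A$ gives $\frac12x_1^{2k}\ge3t'^2$, so that $|e^{-K\varphi}|\le e^{-W'}$. Thus $|He^{-K\varphi}|\le h(t')$ in both cases, and $\|He^{-K\varphi}\|\le1$. This proves the claim.

Set $a:=s^{2k}=(t/eB)^2$. Then
$$(f/\varphi)(s,x_2)=e^{-W-p}\int_0^Ke^{-\tau(a+x_2^2)}\,d\tau.$$
Choose $q$ with $2q\in\{p-1,p\}$. By \eqref{pw} we have $W'\ge p$, so $Ka=4^{k+2}W'\ge2(q+1)$. The coefficient of $x_2^{2q}$ in the last display therefore has modulus
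$$e^{-W-p}a^{-q-1}\int_0^{Ka}\frac{\tau^qe^{-\tau}}{q!}\,d\tau\ge\tfrac12e^{-W-p}a^{-q-1}.$$
On the other hand, $M_{2q}t^{2q}\le e^{-W}/t$. So \eqref{baire} gives
$$e^{-W-p}\le4Ca\,e^{-2q}M_{2q}t^{2q}\le4Ce\,(a/t)\,e^{-W-p}.$$
Since $a/t\to0$ as $t\to0$, this is a contradiction.
\end{proof}

\section{Concluding remarks}\label{remarks}

Whenever $\E_n(M)$ is Noetherian, it is a regular local ring, because its completion is $\RR[\![x]\!]$. It is therefore a unique factorization domain, and every system of linear equations over it that has a formal solution has a solution in the same class. It is Henselian by the implicit function theorem and excellent by the Jacobian criterion \cite[Theorem 102]{Ma2}. By Popescu's theorem \cite{Po}, it has the Artin approximation property for polynomial equations. All of this holds for the weights of Corollary \ref{examples}(1), although Weierstrass division and preparation fail for them. In particular, the extra hypothesis under which Elkhadiri \cite{El} derives Weierstrass division from Noetherianity cannot be dropped.

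Theorem \ref{main} characterizes the Noetherian classes in the plane, but for $n\ge3$ it leaves a gap between the necessary condition and the sufficient condition $(G_2)$. For instance, it does not decide whether $\E_3(M)$ is Noetherian when $m_p=\log(p+e)$. The exponent $2$ is used only in the proof of Proposition \ref{pl}(a), where the barrier $\psi$ costs a factor $\exp(-Cr^2/t^2)$. In the plane, a barrier adapted to each branch is cheaper. I expect that the condition of Theorem \ref{main}(2) is sufficient in all dimensions; by Sections \ref{division} and \ref{noether}, it would be enough to prove Proposition \ref{pl} under this condition.

\end{document}
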